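\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Periodic points and pressure]{Periodic points and pressure for almost every smooth or analytic diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pressure formed with all periodic points of a diffeomorphism is compared with the topological pressure. We work in a scale of regularity classes which contains the analytic and Gevrey classes and whose union is $C^\infty$. In each class and in every dimension it is shown that, for almost every diffeomorphism in the sense of prevalence, the first pressure is at most the second. They are equal whenever hyperbolic measures determine the topological pressure. In particular, the periodic points of almost every surface diffeomorphism grow exactly at the rate of the topological entropy.
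\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed manifold $M$, let $\Lambda$ be a compact invariant set, and let $\varphi\colon\Lambda\to\bR$ be continuous. If $\Lambda$ is a hyperbolic basic set, then the topological pressure $P_{f|\Lambda}(\varphi)$ coincides with the \emph{periodic pressure}
\begin{equation}\label{per}
P_{\rm per}(\Lambda,\varphi)\eqdef\limsup_{n\to\infty}\frac1n\log\sum_{x\in\Fix(f^n)\cap\Lambda}\exp S_n\varphi(x),
\end{equation}
where $S_n\varphi=\varphi+\cdots+\varphi\circ f^{n-1}$ (see~\cite{Bow75,KatHas}). For $\varphi=0$ this says that periodic points grow at the rate of the topological entropy. Bowen~\cite{Bow78} asked whether this remains true for typical diffeomorphisms. Arnold~\cite[Problem 1992-13]{Arn} asked for the weaker statement that the typical growth is at most exponential, a property which Artin and Mazur~\cite{ArtMaz} had shown to be dense for isolated periodic points.

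If typical means Baire generic, both answers are negative. Kaloshin~\cite{Kal} and Berger~\cite{Ber} showed that arbitrarily fast growth is locally generic, and Asaoka~\cite{Asa} found fast growth among analytic maps. Extensions of the pressure formula beyond uniform hyperbolicity have therefore discarded some of the periodic points. The saddle point pressure of Gelfert and Wolf~\cite{GelWol}, which Gelfert~\cite{Gel} applied to the potential $\varphi^u=-\log|\Jac df|_{E^u}|$, fixes a rate and a constant of hyperbolicity before letting $n\to\infty$. For $C^\infty$ surface diffeomorphisms, Burguet~\cite{Bur} recovered the entropy from the saddles whose exponents are bounded away from zero, and Liao and Tong~\cite{LiaTon} obtained exact asymptotics under a restriction of this kind. For the set of all periodic points, Kaloshin and Hunt~\cite{KalHun} gave the bound $\exp(Cn^{1+\delta})$ for prevalent diffeomorphisms, that is, for almost all of them in a measure-theoretic sense.

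We show that for almost every diffeomorphism no periodic point has to be discarded. To state this, realize $M$ as a $d$-dimensional real-analytic submanifold of $\bR^N$ of diameter at most $1$. Let $\pi\colon U\to M$ be the nearest point projection of a tubular neighborhood, chosen so small that $\pi$ is analytic near $\overline U$. A \emph{weight} is a convex function $W\colon[0,\infty)\to[0,\infty)$ with
\[
W(0)=0,\qquad W(t)/t\to\infty,\qquad W(t)=O(e^t).
\]
Let $\cB_W$ be the Banach space of the maps $F\colon\bR^N\to\bR^N$ of the form $F(x)=\sum_{k\in\bZ^N}\widehat F(k)e^{ik\cdot x}$ with
\[
\|F\|_W\eqdef\sum_k|\widehat F(k)|\,e^{W(\log(1+|k|))}<\infty .
\]
Let $\cD_W$ be the open set of those $F$ for which $F(M)\subset U$ and $f=\pi\circ F|_M$ is a diffeomorphism. Such an $f$ is said to be \emph{of class $W$}. The weights $\sigma(e^t-1)$, $\sigma>0$, give the analytic diffeomorphisms, and the weights $\sigma(e^{t/s}-1)$, $s>1$, give the Gevrey ones. Every $C^\infty$ diffeomorphism is of class $W$ for some weight with $W(t)\le t^2$.

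A property holds for \emph{almost every diffeomorphism of class $W$} if there is a Borel probability $\bP$ on $\cB_W$ such that, for every $F_0\in\cB_W$ and $\bP$-almost every $\omega$ with $F_0+\omega\in\cD_W$, the map $\pi\circ(F_0+\omega)|_M$ has the property. This is the prevalence of~\cite{HunSauYor}. Our $\bP$ is an explicit Gaussian measure.

We denote by $B_n(x,\varepsilon)$ the Bowen balls. As in~\cite{Gel}, an ergodic measure is \emph{hyperbolic} if its Lyapunov exponents are non-zero and take both signs.

\begin{theorem}\label{Main}
Let $W$ be a weight. Almost every diffeomorphism $f$ of class $W$ satisfies
\begin{equation}\label{local}
\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log^+\sup_{x\in M}\#\big(\Fix(f^n)\cap B_n(x,\varepsilon)\big)=0,
\end{equation}
and for every compact invariant set $\Lambda$ and every continuous $\varphi\colon\Lambda\to\bR$
\begin{equation}\label{main}
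P_{\rm per}(\Lambda,\varphi)\le P_{f|\Lambda}(\varphi).
\end{equation}
Equality holds if $\Lambda$ is locally maximal and $P_{f|\Lambda}(\varphi)$ is the supremum of $h_\mu(f)+\int\varphi\,d\mu$ over the hyperbolic measures on $\Lambda$. In particular, if $M$ is a surface, then
\begin{equation}\label{bowen}
\limsup_{n\to\infty}\frac1n\log^+\#\Fix(f^n)=h_{\rm top}(f).
\end{equation}
\end{theorem}

Thus, in these classes and in the sense of prevalence, Bowen's question has a positive answer on surfaces. In every dimension the zeta function $\exp\sum_n\#\Fix(f^n)z^n/n$ converges for $|z|<e^{-h_{\rm top}(f)}$. We also obtain equidistribution, and a form of the second equality in~\cite[Theorem 3]{Gel} in which all periodic points are counted. Below, $(df^m)^\wedge$ is the action of $df^m$ on the exterior powers of positive degree.

\begin{corollary}\label{cor}
Let $f$ be as in Theorem~\ref{Main}.
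\begin{enumerate}
\item Suppose that the expression in~\eqref{per} tends to $P_{f|\Lambda}(\varphi)$ along a sequence of integers $n$. Then every weak$*$ limit, along this sequence, of the probabilities proportional to $\sum_{x\in\Fix(f^n)\cap\Lambda}e^{S_n\varphi(x)}\delta_x$ is an equilibrium state of $\varphi$.
\item If $\Lambda$ is locally maximal and all ergodic measures on $\Lambda$ are hyperbolic, then
\[
\sup_{m\ge1}P_{\rm per}\Big(\Lambda,-\frac1m\log\|(df^m)^\wedge\|\Big)
=\sup_\mu\Big(h_\mu(f)+\int_\Lambda\varphi^u\,d\mu\Big),
\]
where $\mu$ runs through the invariant probabilities on $\Lambda$.
\end{enumerate}
\end{corollary}

One half of the proof is a counting theorem which holds for every map.

\begin{theorem}\label{count}
Let $f$ be a diffeomorphism of class $W$ and let $E_n\subset\Fix(f^n)$. Assume that for every $\delta>0$ and all large $n$ we have $|\det(df^n_x-I)|\ge e^{-W(\delta n)}$ on $E_n$. Then~\eqref{local} holds with $E_n$ in place of $\Fix(f^n)$.
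\end{theorem}

This applies to any $C^\infty$ diffeomorphism and to its periodic points with exponents outside a fixed interval $[-\chi,\chi]$. It therefore extends the periodic expansiveness theorem of~\cite{Bur} to all dimensions. The other half of the proof shows that, almost surely, one can take $E_n=\Fix(f^n)$. The point is that $\delta$ is arbitrary. A perturbation of class $W$ supported at the scale $e^{-cn}$, at which an orbit may return to itself, has size only about $e^{-W(cn)}$. So this estimate cannot be obtained by perturbing at that scale.

Our last result is a Ruelle inequality for periodic points. For a periodic point $x$ let $\Sigma^+(x)$ be the sum of its positive Lyapunov exponents, and $\Sigma^-(x)$ the absolute value of the sum of the negative ones.

\begin{theorem}\label{ruelle}
Let $W$ be a weight with $\log W(t)=o(t)$. For almost every diffeomorphism $f$ of class $W$, every compact invariant set $\Lambda$ and every $a\ge0$,
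\begin{multline*}
\limsup_{n\to\infty}\frac1n\log\#\big\{x\in\Fix(f^n)\cap\Lambda\colon\min\{\Sigma^+(x),\Sigma^-(x)\}\le a\big\}\\
\le\max\big\{a,\tfrac12h_{\rm top}(f|\Lambda)\big\}.
\end{multline*}
\end{theorem}

On a surface, with $a<h_{\rm top}(f)$, the periodic points other than saddles with exponents outside $[-a,a]$ thus grow at a strictly smaller rate than~\eqref{bowen}.

\begin{remark}{\rm
The measure $\bP$ depends on $W$. We do not claim that a single measure serves the whole Fr\'echet space of $C^\infty$ maps. One weight does serve any compact $C^\infty$ family $(F_p)$. By Fubini's theorem there are then arbitrarily small $\omega$ such that Theorem~\ref{Main} applies to $F_p+\omega$ for Lebesgue almost every $p$. Note also that we reach the discontinuous potential $\varphi^u$ only through the supremum over $m$ in Corollary~\ref{cor}.
}\end{remark}

Several ideas come from earlier work. Perturbation by interpolation polynomials along an orbit, and the reduction of very close returns to shorter periods, are due to Kaloshin and Hunt~\cite{KalHun}. Lemma~\ref{resonance} is a quantitative form of an observation of Shub and Sullivan~\cite{ShuSul} and of Chow, Mallet-Paret and Yorke~\cite{ChoMalYor}. Counting periodic points by polynomial approximation and B\'ezout's theorem goes back to~\cite{ArtMaz} and to Yomdin~\cite{Yom85}.

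The paper is organized as follows. Section~\ref{sec:prel} collects the results which we quote and introduces the random perturbation. Section~\ref{sec:hyp} bounds the hyperbolicity of typical periodic orbits from below. Theorem~\ref{count} is proved in Section~\ref{sec:count}, and Theorems~\ref{Main} and~\ref{ruelle} in Section~\ref{sec:main}.

\section{Various notions and notation}\label{sec:prel}

The letters $C$ and $c$ denote positive constants which do not depend on $n$ or on the orbit under consideration, and which may change from line to line.

\subsection{Notions from smooth dynamics}

Put $d_n(x,y)=\max_{0\le i<n}|f^i(x)-f^i(y)|$, and let $B_n(x,\varepsilon)$ be the closed $d_n$-ball. We use two classical theorems about a $C^\infty$ diffeomorphism $f$.

\smallskip
\noindent\emph{Yomdin's theorem} (\cite{Yom87,Gro}; see~\cite{Buz} for this form). For every $\eta>0$ there are $\varepsilon>0$ and $C$ such that every ball $B_n(x,\varepsilon)$ is covered by the images of at most $Ce^{\eta n}$ maps $\psi\colon[0,1]^d\to M$ for which all $f^i\circ\psi$, $0\le i<n$, are $1$-Lipschitz.

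\smallskip
\noindent\emph{Katok's theorem} (\cite{Kat}, \cite[Supplement]{KatHas}; see~\cite{AviCroWil} for arbitrary dimension). Let $\mu$ be a hyperbolic measure and $\eta>0$. Every neighborhood of the support of $\mu$ contains a basic set, possibly a periodic orbit, whose entropy exceeds $h_\mu(f)-\eta$ and whose invariant measures all lie in a prescribed weak$*$ neighborhood of $\mu$.

\smallskip
We also need an elementary fact. Let $B$ be an $N\times N$ matrix, and suppose that $|(\zeta-B)w|\le\eta|w|$ for some complex vector $w\ne0$. Then $|\det(\zeta-B)|\le\eta(|\zeta|+\|B\|)^{N-1}$, so $B$ has an eigenvalue $\lambda$ with
\begin{equation}\label{eig}
|\lambda-\zeta|^N\le\eta\,(|\zeta|+\|B\|)^{N-1}.
\end{equation}
We denote by $\gamma(B)$ the distance from the spectrum of $B$ to the unit circle.

\subsection{The random perturbation}

By convexity, every weight satisfies
\begin{equation}\label{convex}
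W(st)\le sW(t)\qquad\text{for }0\le s\le1 .
\end{equation}
A $C^\infty$ map on $M$ extends to a periodic $C^\infty$ map $F$. Choose $b_0=0$ and, for $j\ge1$, numbers $b_j\ge j^2$ with $e^{b_j}\ge2^j\sum_k|\widehat F(k)|(1+|k|)^j$. Then $W(t)=\sup_{j\ge0}(jt-b_j)$ is a weight, $W(t)\le t^2$, and $F\in\cB_W$. The same choice can be made for a compact family of maps.

Fix a weight $W$. Let $\bP$ be the law of
\[
\omega(x)=\sum_{k\in\bZ^N}a_k\big(\xi_k\cos k\cdot x+\xi_k'\sin k\cdot x\big),\qquad a_k=e^{-2W(\log(1+|k|))},
\]
where $\xi_k,\xi_k'$ are independent standard Gaussian vectors in $\bR^N$. Since $W(t)/t\to\infty$, we have $\bE\|\omega\|_W<\infty$. The Cameron--Martin space $\cH$ of $\bP$ has the norm $\|P\|_\cH^2=\sum_k|\widehat P(k)|^2a_k^{-2}$.

We use two standard facts on Gaussian measures (see~\cite{Bog}). The variance of a continuous linear functional is the square of its norm on the Cameron--Martin space. Conditioning on finitely many such functionals gives a Gaussian measure whose Cameron--Martin space is their common kernel in $\cH$.

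Fix $F_0\in\cB_W$, and put $F=F_0+\omega$ and $f=\pi\circ F$. We extend $\pi$ to a Borel map $\bR^N\to M$, so that orbits are defined for all $\omega$. It suffices to prove almost sure statements on each of the countably many events
\[
\Omega=\{F\in\cD_W,\ \|F\|_W\le m\},\qquad m=1,2,\ldots
\]
On $\Omega$, the map $f$ is smooth on a neighborhood of $M$ in $\bR^N$ and sends it into $M$. Let $A(x)=d\pi_{F(x)}\,dF_x$ be its derivative in $\bR^N$. There is $L\ge3$, uniform on $\Omega$, such that for $x,y\in M$
\begin{equation}\label{lip}
\begin{gathered}
\|dF_x\|,\ \|A(x)\|\le L,\qquad |f(x)-f(y)|,\ \|A(x)-A(y)\|\le L|x-y|,\\
|f(y)-f(x)-A(x)(y-x)|\le L|x-y|^2 .
\end{gathered}
\end{equation}
If $f^n(x)=x$, then the eigenvalues of $A(f^{n-1}(x))\cdots A(x)$ are those of $df^n_x$ together with $N-d$ zeros.

\subsection{The depth and the cost of a cycle}

An \emph{$n$-cycle} is any sequence $z=(z_i)_{i\in\bZ/n\bZ}$ in $M$. Put $B(z)=A(z_{n-1})\cdots A(z_0)$. The \emph{depth} of $z$ is
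\[
\Theta(z)\eqdef-\log\max\Big\{\gamma(B(z)),\ \max_i|f(z_i)-z_{i+1}|\Big\}.
\]
It is invariant under cyclic shifts, and it is large when $z$ is nearly a non-hyperbolic periodic orbit. The \emph{cost} of the index $i$ is
\[
\cN(z,i)\eqdef\inf_{0<\theta\le1}\Big(\frac n\theta+W(4\theta n)+\sum_{j\ne i}\log^+\frac{e^{-\theta n}}{|z_i-z_j|}\Big)\in[n,\infty].
\]
It is finite if $z_i$ differs from all other $z_j$.

\section{Properties of typical periodic orbits}\label{sec:hyp}

\subsection{The depth is bounded by the cost}

\begin{lemma}\label{interp}
Let $z$ be an $n$-cycle with $\cN(z,i)<\infty$, and let $(v,E)\in\bR^N\times\bR^{N\times N}$. There is $P\in\cH$ with $1$-jet $(v,E)$ at $z_i$, with zero $1$-jet at every $z_j$, $j\ne i$, and with $\|P\|_\cH\le e^{C\cN(z,i)}|(v,E)|$.
\end{lemma}

\begin{proof}
Let $D\ge1$ be an integer, and let $\|\cdot\|_1$ be the sum of the moduli of the Fourier coefficients. For $j\ne i$ choose a coordinate $s$ such that $u=z_i^s-z_j^s$ satisfies $|u|\ge|z_i-z_j|/\sqrt N$. Put
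\[
b=\min\{D,\lfloor1/|u|\rfloor\},\qquad p_j(x)=\frac{\sin b(x^s-z_j^s)}{\sin bu}.
\]
Since $\min\{D|u|,1/2\}\le b|u|\le1$, we have
\[
\|p_j\|_1\le4\sqrt N\max\big\{1,(D|z_i-z_j|)^{-1}\big\}.
\]
The product $p=\prod_{j\ne i}p_j$ equals $1$ at $z_i$ and vanishes at the other points. With the sine taken coordinatewise, the map
\[
P(x)=p(x)^2\big(v+(E-2v\otimes dp_{z_i})\sin(x-z_i)\big)
\]
has the required jets. Its frequencies satisfy $1+|k|\le2nD$, and $|dp_{z_i}|\le nD\|p\|_1$. Hence
\[
\|P\|_\cH\le CnD\,e^{2W(\log2nD)}\|p\|_1^3\,|(v,E)|.
\]
Take $\theta$ realizing the cost up to a factor $2$. If $\theta n\ge\sqrt n$, let $D=\lceil e^{\theta n}\rceil$. Then $\log2nD\le4\theta n$, and the bound follows. If $\theta n<\sqrt n$, let $D=1$. Then $W(\log2n)\le Cn$, and $\log\|p\|_1$ exceeds the sum in the cost by at most $Cn+\theta n^2\le Cn+n/\theta$.
\end{proof}

\begin{proposition}\label{depth}
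Almost surely on $\Omega$ there is a constant $C_f$ such that $\Theta(z)\le C_f\,\cN(z,i)$ for every $n\ge1$, every $n$-cycle $z$ and every $i$.
\end{proposition}

\begin{proof}
Fix $x\in M$ and $n$. Let $x_j=f^j(x)$, and let $\mathbf x$ be the $n$-cycle $(x_0,\ldots,x_{n-1})$. Let $\cF_j$ be the $\sigma$-algebra generated by the $1$-jets of $F$ at $x_0,\ldots,x_{j-1}$. The point $x_j$ is $\cF_j$-measurable. By induction on $j$, the law of $\omega$ given $\cF_j$ is Gaussian, and its Cameron--Martin space consists of the $P\in\cH$ with zero $1$-jet at $x_0,\ldots,x_{j-1}$.

The event $\{\cN(\mathbf x,n-1)\le s\}$ belongs to $\cF_{n-1}$. On it, by Lemma~\ref{interp}, the $1$-jet $(u,E)$ of $F$ at $x_{n-1}$ has conditional covariance at least $e^{-Cs}I$. Its conditional density is therefore at most $e^{Cs}$.

On $\Omega$ we have $x_n=\pi(u)$ and $B(\mathbf x)=d\pi_uEG$ with an $\cF_{n-1}$-measurable matrix $G$. The set of $u\in U$ with $|\pi(u)-x|\le\rho$ has volume at most $C\rho^d$. For each such $u$, the set of $E$ with $\|E\|\le L$ and $\gamma(d\pi_uEG)\le\tau$ has volume at most $C\tau$, uniformly in $G$. Indeed, the eigenvalues are homogeneous of degree one in $E$, so each ray from the origin meets this set in at most $N$ intervals of length $C\tau$. Therefore
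\begin{equation}\label{small}
\bP\big(\Omega,\ \cN(\mathbf x,n-1)\le s,\ |x_n-x|\le\rho,\ \gamma(B(\mathbf x))\le\tau\big)\le e^{Cs}\rho^d\tau .
\end{equation}

Let $K$ be a large integer. For each integer $s\ge1$ choose an $e^{-Ks}$-dense set $X_s\subset M$ with at most $Ce^{dKs}$ points, and put
\[
\rho=e^{C_1s-Ks},\qquad\tau=e^{C_1s-Ks/N},
\]
where $C_1$ is large in terms of $L$. The sum of the bounds~\eqref{small} over all $s$, all $n\le s$ and all $x\in X_s$ is at most $\sum_se^{Cs-Ks/N}$, with $C$ independent of $K$. This tends to $0$ as $K\to\infty$. So almost surely there are arbitrarily large $K$ for which none of these events occurs. Fix such a $K$.

Let $z$ be an $n$-cycle with $\cN(z,i)<\infty$. We may assume $i=n-1$. Put $s=\lceil\cN(z,i)\rceil+n$, and suppose that $\Theta(z)\ge Ks$. Take $x\in X_s$ within $e^{-Ks}$ of $z_0$. By~\eqref{lip},
\[
|x_j-z_j|\le(L+1)^ne^{-Ks}\qquad(0\le j\le n),
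\]
and in particular $|x_n-x|\le\rho$. The distances $|z_i-z_j|$, $j\ne i$, are at least $e^{-2s}$. They are thus at most halved in passing from $z$ to $\mathbf x$, which gives $\cN(\mathbf x,n-1)\le s$. Finally $\|B(\mathbf x)-B(z)\|\le nL^n(L+1)^ne^{-Ks}$. Applying~\eqref{eig} to an eigenvector of $B(z)$, we get $\gamma(B(\mathbf x))\le\tau$. One of the excluded events has occurred. Hence $\Theta(z)<Ks\le3K\cN(z,i)$.
\end{proof}

\subsection{Approximate periods}

The rest of this section is deterministic. Let $x$ have minimal period $n$, and put $y_i=f^i(x)$ and $\Delta_j=\max_i|y_{i+j}-y_i|$. For $t>0$ define
\[
q(t)\eqdef\gcd\{j\in\bZ\colon\Delta_j\le e^{-t}\},\qquad\beta(t)\eqdef\frac t{q(t)} .
\]
For $t'\le t$ we have $q(t')\mid q(t)\mid n$, and $q(t)=n$ for large $t$. Modulo $n$, every multiple of $q(t)$ is a sum of at most $n$ integers $j$ with $\Delta_j\le e^{-t}$. As $\Delta_j$ is subadditive in $j$,
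\begin{equation}\label{cong}
|y_i-y_j|\le ne^{-t}\qquad\text{whenever }i\equiv j\bmod q(t).
\end{equation}
Let $z^t$ be the $q(t)$-cycle $(y_0,\ldots,y_{q(t)-1})$. By~\eqref{cong}, both $|z^t_i-y_i|$ and $|f(z^t_i)-z^t_{i+1}|$ are at most $ne^{-t}$ for all $i\in\bZ$. We call $t$ \emph{stable} if $q(2t/3)=q(t)$.

\begin{lemma}\label{stable}
If $\beta(t)\ge1$, there is a stable $t^*\in[t^{1/3},t]$ with $\beta(t^*)\ge\beta(t)$.
\end{lemma}

\begin{proof}
Let $t^*=(2/3)^mt$ with $m\ge0$ minimal such that $t^*$ is stable. Each of the $m$ steps at least halves $q$, so it increases $\beta$. Moreover $2^m\le q(t)\le t$, whence $t^*\ge t^{1-\log_2(3/2)}\ge t^{1/3}$.
\end{proof}

Each drop of the approximate period forces an eigenvalue close to a root of unity.

\begin{lemma}\label{resonance}
There is $K_0=K_0(L,N)$ with the following property. Let $t\ge t'\ge t''$, where $t$ is stable and $q(t')<q(t)$. Put $p=q(t'')$, and assume $t''\ge K_0(p+\log n)$. Then $B(z^{t''})$ has an eigenvalue within $e^{-t''/(4N)}$ of a number $\zeta$ with
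\[
\zeta^{q(t)/p}=1,\qquad\zeta^{q(t')/p}\ne1 .
\]
\end{lemma}

\begin{proof}
Write $z=z^t$, $j=q(t')$ and $B=B(z^{t''})$. Put $v_i=z_{i+j}-z_i$ and $V=\max_i|v_i|$. Since $j$ is not a multiple of $q(2t/3)$, we have $\Delta_j>e^{-2t/3}$. With~\eqref{cong} this gives
\[
\tfrac12e^{-2t/3}\le V\le ne^{-t''}.
\]
Also $|z_i-z_i^{t''}|\le ne^{-t''}$. Hence, by~\eqref{lip},
\[
|v_{i+1}-A(z_i^{t''})v_i|\le LV^2+2ne^{-t}+Lne^{-t''}V\le6Lne^{-t''/3}V .
\]
Put $w_a=v_{ap}$ and $\sigma=6n^2L^pe^{-t''/3}$, so that $\sigma\le1/2$. Iterating the last inequality at most $p$ times, we get
\[
|w_{a+1}-Bw_a|\le\sigma V,\qquad V\le L^p\max_a|w_a|+\sigma V .
\]
Expand $w_a=\sum_\zeta\widehat w_\zeta\zeta^a$ over the roots of $\zeta^{q(t)/p}=1$. The first inequality gives $|(\zeta-B)\widehat w_\zeta|\le\sigma V$ for every $\zeta$. The second gives a $\zeta$ with $|\widehat w_\zeta|\ge V/(2nL^p)$.

The vector $\widehat w_\zeta$ is $\zeta^{j/p}-1$ times the corresponding Fourier coefficient of $(z_{ap})_a$. Hence $\zeta^{j/p}\ne1$. By~\eqref{eig}, $B$ has an eigenvalue $\lambda$ with
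\[
|\lambda-\zeta|^N\le2nL^p\sigma(1+L^p)^{N-1}\le e^{-t''/4},
\]
provided that $K_0$ is large.
\end{proof}

\subsection{The descent}

Assume now that $f$ satisfies the conclusion of Proposition~\ref{depth}. Fix $\delta>0$ and put $r=W(\delta n)/n$, which tends to infinity with $n$. Suppose that the point $x$ of minimal period $n$ satisfies
\begin{equation}\label{bad}
\gamma(df^n_x)\le e^{-W(\delta n)} .
\end{equation}
We show that the approximate period must then drop many times.

\begin{lemma}\label{descent}
Let $0<\kappa\le1/40$ and $c_0>0$. Let $n$ be large in terms of $f$, $\delta$, $\kappa$ and $c_0$, and assume~\eqref{bad}. If $t$ is stable, $n^{c_0}\le t\le W(\delta n)$ and $\beta(t)\ge r^{1-\kappa}$, then there is a stable $t^*\in[t^{1/12},t]$ with $q(t^*)<q(t)$ and $\beta(t^*)\ge r^{1-4\kappa}$.
\end{lemma}

\begin{proof}
Write $q=q(t)$, $\beta=\beta(t)$ and $z=z^t$. As $n\to\infty$, we have $q+\log n=o(t)$ uniformly.

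We first note that $\Theta(z)\ge t/(4N)$. If $q=n$, this follows from~\eqref{bad}. If $q<n$, it follows from Lemma~\ref{resonance} applied to the triple $(T,t,t)$, where $T$ is so large that $q(2T/3)=n$.

Put $\theta=r^{-2\kappa}$ and $\ell=\theta q$, and note that $\theta^{-1}\le\beta^{1/10}$. Thus $q/\theta=o(t)$. By~\eqref{convex} also $W(4\theta q)\le4\theta qr/\delta=o(t)$. Choose $0\le i<q$ so that
\[
k=\#\{0\le j<q\colon|z_j-z_i|\le e^{-\ell}\}
\]
is minimal. Let $\nu(s)$ be the number of $j\ne i$, $0\le j<q$, with $|z_j-z_i|\le e^{-s}$. With this $\theta$, the sum in the cost of $i$ equals $\int_\ell^\infty\nu(s)\,ds$. Proposition~\ref{depth} therefore gives $\int_\ell^\infty\nu(s)\,ds\ge ct$. Put $s_0=6q\log L$. Since $\nu\le k$ on $[\ell,\infty)$, one of the following two cases occurs.

\smallskip
\emph{Case 1: $k\ge c\beta$.} Put $m=q/k$. For every $a\in\bZ$, the closed ball of radius $e^{-\ell}$ about $z_a$ contains at least $k$ terms of the cycle. So it contains $z_j$ and $z_{j+p_a}$ for some $j$ and some $1\le p_a\le m$. As $ne^{-t}\le e^{-\ell}$, the points $y_j$ and $y_{j+p_a}$ lie within $3e^{-\ell}$ of $y_a$. Hence
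\[
|y_{a+p_a}-y_a|\le\eta\eqdef3(L^m+1)e^{-\ell}.
\]
Starting in $[-q,0)$ and iterating $a\mapsto a+p_a$, we reach $[0,m)$ in at most $q$ steps. Together with~\eqref{cong}, this shows that every point of the orbit lies within $(q+1)\eta$ of some $y_a$ with $0\le a<m$. For these $a$ we have $|f^{p_0}(y_a)-y_a|\le L^m\eta$. Consequently
\[
\Delta_{p_0}\le(q+2)(L^m+1)\eta .
\]
Now $m/\ell=1/(\theta k)\to0$. Also $q\ge k\ge\theta^{-2}\to\infty$, so $\ell\ge\sqrt q\to\infty$. It follows that $\Delta_{p_0}\le e^{-\ell/2}$. For $t'=\ell/2$ we obtain $q(t')\le q/k<q$ and $\beta(t')\ge\theta k/2\ge c\theta\beta$.

\smallskip
\emph{Case 2: $\int_{s_0}^\infty\nu(s)\,ds\ge ct$.} Let $s_0\le s\le t$, and let $j$ be counted by $\nu(s)$. Iterating the pair $y_i,y_j$ at most $q$ times and using~\eqref{cong}, we get
\[
\Delta_{j-i}\le L^qe^{-s}+2ne^{-t}\le e^{-2s/3}.
\]
So $q(2s/3)$ divides $j-i$, and
\[
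\nu(s)\le\frac q{q(2s/3)}-1 .
\]
Since $t$ is stable, $\nu(t)=0$. As $\int_{s_0}^tds/s\le\log\beta$, there is $s\in[s_0,t]$ with $s\nu(s)\ge ct/\log\beta$. For $t'=2s/3$ we obtain $q(t')<q$ and $\beta(t')\ge t'\nu(s)/q\ge c\beta/\log\beta$.

\smallskip
In both cases $\theta q/2\le t'\le t$, $q(t')<q$, and
\[
t'\ge\beta(t')\ge\frac{c\theta\beta}{\log\beta}\ge\max\{\beta^{1/2},r^{1-4\kappa}\}.
\]
Hence $t=\beta q\le2\beta^{11/10}t'\le(t')^4$. Now apply Lemma~\ref{stable} to $t'$.
\end{proof}

\begin{proposition}\label{hyp}
For almost every diffeomorphism of class $W$ all periodic points are hyperbolic, and for every $\delta>0$ and all large $n$ we have $\gamma(df^n_x)>e^{-W(\delta n)}$ for every $x\in\Fix(f^n)$.
\end{proposition}

\begin{proof}
A periodic orbit, taken with its minimal period, has finite cost. By Proposition~\ref{depth} it is hyperbolic. In particular each $\Fix(f^n)$ is finite.

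Suppose that~\eqref{bad} holds at a point of large minimal period $n$. We have $\beta(W(\delta n))\ge r$. By Lemma~\ref{stable} there is a stable $t_0\in[n^{1/3},W(\delta n)]$ with $\beta(t_0)\ge r$. Apply Lemma~\ref{descent} with $c_0=12^{-N-2}$ and, successively, $\kappa=4^{a-N}/40$ for $a=0,\ldots,N$. This gives stable numbers $t_0>t_1>\cdots>t_{N+1}\ge n^{c_0}$ with
\[
q(t_0)>q(t_1)>\cdots>q(t_{N+1})=p,\qquad\beta(t_{N+1})\ge r^{9/10}.
\]
For large $n$, Lemma~\ref{resonance} applies to each triple $(t_a,t_{a+1},t_{N+1})$. It gives numbers $\zeta_0,\ldots,\zeta_N$, each within $1/n$ of an eigenvalue of the same matrix $B(z^{t_{N+1}})$.

These numbers are distinct: for $a<b$ we have $\zeta_b^{q(t_{a+1})/p}=1$ and $\zeta_a^{q(t_{a+1})/p}\ne1$. They are $n$-th roots of unity, so their mutual distances are at least $4/n$. An $N\times N$ matrix would then have $N+1$ distinct eigenvalues, which is impossible.

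This proves the bound for points of large minimal period $n$. It extends to all of $\Fix(f^n)$ for large $n$. Indeed, $\gamma(B^k)\ge\gamma(B)$, the weight increases to infinity, and there are only finitely many points of bounded period.
\end{proof}

\section{Proof of Theorem~\ref{count}}\label{sec:count}

Let $f=\pi\circ F$ with $F\in\cD_W$. Fix $\eta>0$, take $\varepsilon$ from Yomdin's theorem, and put $\rho=e^{-\eta n}$. By subdividing the cube $[0,1]^d$, we cover any ball $B_n(x,\varepsilon)$ by $Ce^{(d+1)\eta n}$ subsets of $M$ of $d_n$-diameter at most $\rho$. It suffices to show that, for large $n$, each such set $X$ contains at most $e^{\eta n}$ points of $E_n$.

\smallskip
\emph{An analytic approximation.} Put $D=e^{\eta n/4}$. Let $F_D$ be the part of the Fourier series of $F$ with $1+|k|\le D$, and let $g=\pi\circ F_D$. For large $n$, the map $g$ sends a fixed real neighborhood of $M$ into $M$, and on this neighborhood
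\begin{equation}\label{approx}
|g-f|\le Ce^{-W(\eta n/4)} .
\end{equation}
On the strip $|\operatorname{Im}w|\le1/D$, the derivative of $F_D$ is bounded by $e\sum_k|k||\widehat F(k)|$. The map $\pi$ extends holomorphically to a complex neighborhood of $F(M)$. So there is $L_1\ge2$, independent of $n$, such that $g$ is holomorphic and $L_1$-Lipschitz on each complex ball of radius $1/D$ centered on $M$. Consequently $g^m$ maps the complex ball of radius $D^{-1}L_1^{-m}$ about $y\in M$ holomorphically into the ball of radius $1$ about $g^m(y)$.

Choose an integer $K\ge2$ with $2K^{-1}\log L_1\le\eta/4$. Then choose $\delta>0$ with $\delta\le\eta/40$ and $\delta NK<\eta$. Put $b=e^{-2W(\delta n)}$. This number decays faster than any exponential in $n$, and $e^{-W(\eta n/4)}\le b^5$ by~\eqref{convex}.

\smallskip
\emph{A system of equations.} Take integers $0=n_0<\cdots<n_K=n$ with $m_j=n_{j+1}-n_j\le2n/K$. Near $M^K\subset\bR^{NK}$ define
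\[
\Psi(w_0,\ldots,w_{K-1})=\big(f^{m_j}(w_j)-w_{j+1}\big)_{0\le j<K},\qquad w_K=w_0 .
\]
Its first and second derivatives are bounded by $e^{Cn}$. Each $y\in E_n$ gives a zero $w(y)=(f^{n_j}(y))_j$, at which
\[
|\det d\Psi|=|\det(df^n_y-I)|\ge e^{-W(\delta n)} .
\]
Hence $\|(d\Psi_{w(y)})^{-1}\|\le1/b$ for large $n$. On the closed ball of radius $b^2$ about $w(y)$ we therefore have
\[
|\Psi(w)-\Psi(w')|\ge\tfrac12b\,|w-w'| .
\]
It follows that the open balls $Q_y$ of radius $b^2/2$ about the points $w(y)$ are disjoint. On the boundary of $Q_y$ we have $|\Psi|\ge b^3/4$, and the degree of $\Psi$ on $Q_y$ at $0$ is $\pm1$.

\smallskip
\emph{A polynomial system.} Fix $x\in X$ and put $R=\lceil15W(\delta n)\rceil$, so that $2^{-R}\le b^5$. Define $\Psi^*$ by replacing $f^{m_j}$ in $\Psi$ with the Taylor polynomial of degree $R$ of $g^{m_j}$ at $f^{n_j}(x)$.

If $y\in E_n\cap X$ and $w\in Q_y$, then $|w_j-f^{n_j}(x)|\le2\rho$. On the other hand $D^{-1}L_1^{-m_j}\ge e^{-\eta n/2}\ge4\rho$. By Cauchy's estimates on complex lines, the Taylor remainder at $w_j$ is at most $2^{-R}$. By~\eqref{approx}, $|g^{m_j}(w_j)-f^{m_j}(w_j)|\le e^{Cn}b^5$. Thus $|\Psi^*-\Psi|\le b^4$ on $Q_y$ for large $n$.

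By Sard's theorem, $\Psi^*$ has a regular value $\xi$ with $|\xi|\le b^4$. By homotopy invariance of the degree, the equation $\Psi^*=\xi$ has a solution in each $Q_y$, $y\in E_n\cap X$. These are non-degenerate solutions of $NK$ polynomial equations of degree at most $R$ in $NK$ unknowns. B\'ezout's theorem and $W(t)=O(e^t)$ give
\[
\#(E_n\cap X)\le R^{NK}\le(Ce^{\delta n})^{NK}\le e^{\eta n}
\]
for large $n$. This proves Theorem~\ref{count}.\qed

\section{Proofs of Theorems~\ref{Main} and~\ref{ruelle}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $f$ satisfy the conclusion of Proposition~\ref{hyp}, which defines a Borel subset of $\cD_W$. By~\eqref{convex}, for every $\delta>0$ and all large $n$,
\[
|\det(df^n_x-I)|\ge e^{-dW(\delta n/d)}\ge e^{-W(\delta n)}\qquad\text{on }\Fix(f^n).
\]
So Theorem~\ref{count} gives~\eqref{local}.

Given $\eta>0$, choose $\varepsilon$ so that, for large $n$, each $B_n(x,\varepsilon)$ contains at most $e^{\eta n}$ points of $\Fix(f^n)$. We may also assume that $|\varphi(x)-\varphi(y)|\le\eta$ whenever $|x-y|\le\varepsilon$. If $Y$ is a maximal $(n,\varepsilon)$-separated subset of $\Lambda$, then
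\[
\sum_{x\in\Fix(f^n)\cap\Lambda}e^{S_n\varphi(x)}\le e^{2\eta n}\sum_{y\in Y}e^{S_n\varphi(y)} .
\]
Hence $P_{\rm per}(\Lambda,\varphi)\le P_{f|\Lambda}(\varphi)+2\eta$, and~\eqref{main} follows.

Let $\Lambda$ be locally maximal and let $\mu$ be a hyperbolic measure on $\Lambda$. Katok's theorem, applied in an isolating neighborhood of $\Lambda$, gives a basic set $\Gamma\subset\Lambda$ with
\[
h_\mu(f)+\int\varphi\,d\mu-2\eta\le P_{f|\Gamma}(\varphi)=P_{\rm per}(\Gamma,\varphi)\le P_{\rm per}(\Lambda,\varphi).
\]
This proves the statement on equality. On a surface, ergodic measures of positive entropy are hyperbolic, by Ruelle's inequality for $f$ and $f^{-1}$. This gives~\eqref{bowen} if $h_{\rm top}(f)>0$. If $h_{\rm top}(f)=0$, then~\eqref{bowen} follows from~\eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The probabilities in (1) are invariant. Let $\mu$ be a limit of them. For every continuous $\psi$, Jensen's inequality and~\eqref{main} give
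\[
P_{f|\Lambda}(\varphi)+\int\psi\,d\mu\le P_{\rm per}(\Lambda,\varphi+\psi)\le P_{f|\Lambda}(\varphi+\psi).
\]
So $\mu$ is tangent to the pressure at $\varphi$. The entropy map of a $C^\infty$ diffeomorphism is upper semi-continuous~\cite{New}. Hence $\mu$ is an equilibrium state~\cite[Theorem 9.15]{Wal}.

In (2), Theorem~\ref{Main} allows us to replace each periodic pressure by the topological one. The resulting identity is~\cite[Theorem 2]{Gel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ruelle}]
Fix an integer $K>2$ and a rational $a\ge0$. Call a periodic point \emph{weak} if $\min\{\Sigma^+,\Sigma^-\}\le a$. Call $x\in\Fix(f^n)$ \emph{repetitive} if for every $0\le i<n$ there is $j\ne i$, $0\le j<n$, with $|f^i(x)-f^j(x)|\le n^{-K}$.

\smallskip
\emph{Weak points which are not repetitive.} We use a Kac--Rice estimate. Let $\phi_0$ be a Gevrey function supported in the unit ball of $\bR^N$, equal to $1$ on the ball of radius $1/2$, whose Fourier transform satisfies $|\widehat\phi_0(u)|\le Ce^{-c|u|^{1/2}}$. Put $\sigma=n^{-K}/2$, and cover $M$ by $Cn^{Kd}$ open balls of radius $\sigma/2$ centered on $M$. Consider one such ball $Q$, with center $y$, and let $\phi$ be the periodization of $\phi_0((\cdot-y)/\sigma)$.

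Our assumption gives $W(\log(1+|k|))\le C(1+|k|)^{1/(8K)}$. For $|k|\le n^{4K}$ this is at most $C\sqrt n$. For $|k|>n^{4K}$ we have $|\widehat\phi(k)|\le Ce^{-c|k|^{3/8}}$. Hence $\|\phi\|_\cH\le e^{C\sqrt n}$.

Let $J$ be the set of $x\in M$ such that $f^{n-1}(x)\in Q$ and $f^j(x)\notin\operatorname{supp}\phi$ for $0\le j<n-1$. On $\Omega$ this set is open. Let $Z$ be the number of weak points in $\Fix(f^n)\cap J$. A weak point satisfies
\[
|\det(df^n_x-I)|\le2^de^{n\Sigma^+(x)}=2^de^{n\Sigma^-(x)}|\Jac df^n_x|,
\]
and therefore $|\det(df^n_x-I)|\le Ce^{an}(1+|\Jac df^{n-1}_x|)$. Near a hyperbolic fixed point of $f^n$, the set $\{|f^n(x)-x|\le\rho\}$ has volume asymptotic to a constant times $\rho^d/|\det(df^n-I)|$. So, almost surely on $\Omega$,
\begin{equation}\label{kac}
Z\le Ce^{an}\liminf_{\rho\to0}\rho^{-d}\int_J\big(1+|\Jac df^{n-1}_x|\big)\mathbf 1_{\{|f^n(x)-x|\le\rho\}}\,dx .
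\end{equation}

Write $\omega=\omega'+\xi\phi/\|\phi\|_\cH$, where $\xi$ is a standard Gaussian vector in $\bR^N$ independent of $\omega'$. The set $J$, and on it $f^{n-1}$ and its Jacobian, depend only on $\omega'$. Fix $\omega'$ such that $\omega\in\Omega$ for some $\xi$. For that $\xi$ the map $f$ is a diffeomorphism, so
\[
\int_J\big(1+|\Jac df^{n-1}_x|\big)\,dx\le2\vol M .
\]
For $x\in J$, the vector $F(f^{n-1}(x))$ is a function of $\xi$ whose law has density at most $C\|\phi\|_\cH^N$. The probability that it lies in $U$ and projects within $\rho$ of $x$ is thus at most $C\|\phi\|_\cH^N\rho^d$. By~\eqref{kac} and Fatou's lemma,
\[
\bE(\mathbf 1_\Omega Z)\le e^{an+C\sqrt n}.
\]
The orbit of a point which is not repetitive meets $J$ for one of the balls $Q$. By Markov's inequality and the Borel--Cantelli lemma, almost surely the weak non-repetitive points grow at rate at most $a$. This holds simultaneously for all $K$ and all rational $a$.

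\smallskip
\emph{Repetitive points.} Here we use a coding by pointers, as in Lempel--Ziv compression. Put $h=h_{\rm top}(f|\Lambda)$. Given $\eta>0$, take $\varepsilon$ from~\eqref{local} so that, for large $n$, each $B_n(x,\varepsilon)$ contains at most $e^{\eta n}$ points of $\Fix(f^n)$. Let $m=\lfloor(K-2)\log n/\log L\rfloor$. For large $n$ we can cover $\Lambda$ by at most $e^{m(h+\eta)}$ sets of $d_m$-diameter at most $\varepsilon/2$. Cut $\{0,\ldots,n-1\}$ into $b=\lceil n/m\rceil$ consecutive blocks of length $m$, the last one possibly shorter.

Let $x\in\Lambda$ be repetitive. For the first index $i$ of each block, choose a partner $j\ne i$ as in the definition. Then
\[
|f^{i+s}(x)-f^{j+s}(x)|\le n^{-2}\qquad(0\le s<m).
\]
Either $j<i$ for at least half of the blocks, or $j>i$ for more than half of them. Call the blocks of this majority \emph{copied}, with the exception of the first block.

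The pointers $i+s\mapsto j+s$ out of copied blocks all go in the same direction. Following them from any index, we arrive after at most $n$ steps at an index which, modulo $n$, lies in a block that is not copied. The accumulated error is at most $1/n$.

Record the list of partners and, for each block which is not copied, an element of the cover containing $f^i(x)$. Two points with the same record have $d_n$-distance at most $\varepsilon/2+2/n\le\varepsilon$. The number of repetitive points in $\Lambda$ is therefore at most
\[
e^{\eta n}\,n^b\,e^{m(h+\eta)(b/2+1)}
=\exp\Big(n\Big(\frac h2+\frac{3\eta}2+\frac{\log L}{K-2}+o(1)\Big)\Big).
\]
Let $\eta\to0$ and $K\to\infty$, and approximate a real $a$ from above by rationals. This proves Theorem~\ref{ruelle}.
\end{proof}

\end{document}
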